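\documentclass[11pt]{amsart}
\usepackage[text={428pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{mainvol}{Theorem \ref{t.vol}}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbf B}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\XX}{\mathcal X}
\newcommand{\Lb}{\overline{\mathcal L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\indc}{\mathbf 1}
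\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}

\begin{document}

\title[Complete asymptotics of the number of small sections]{Complete asymptotics of the arithmetic Hilbert--Samuel function for the supremum norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integral sections of supremum norm at most one of the $k$-th power of an ample Hermitian line bundle on a regular arithmetic variety, and prove that the logarithm of their number has an asymptotic expansion to all orders in $k$. The main step is a complete expansion for the volume of the unit ball of the supremum norm on a space of holomorphic sections. It consists of integrals of universal curvature polynomials and of a second series carried by the real locus. The proof treats the uniform measure on the ball as a Gibbs measure with a hard constraint, and shows that it depends locally and smoothly on the geometry.
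\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a projective variety over a field, the dimension of the space of sections of the $k$-th power of an ample line bundle is a polynomial in $k$ for large $k$. In Arakelov geometry, this dimension is replaced by the logarithm of a number of lattice points. Let $\XX$ be an integral scheme, projective and flat over $\Z$, of relative dimension $n\geq1$, and let $\Lb$ be a Hermitian line bundle on $\XX$. The arithmetic Hilbert--Samuel function is
\begin{equation*}
\hat h^0(k\Lb):=\log\#\Big\{s\in H^0(\XX,\mathcal L^k)\ :\ \sup_{\XX(\CC)}|s|\leq1\Big\}.
\end{equation*}
Its leading order for ample $\Lb$ was found by Gillet and Soul\'e~\cite{GS91,GS92}, using their arithmetic Riemann--Roch theorem and the asymptotics of analytic torsion of Bismut and Vasserot~\cite{BV}. Abbes and Bouche~\cite{AB} gave a direct proof and Zhang~\cite{Zh} treated singular varieties. When the generic fibre is smooth, these methods give
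\begin{equation}\label{e.known}
\hat h^0(k\Lb)=\frac{\Lb^{\,n+1}}{(n+1)!}\,k^{n+1}+O(k^n\log k),
\end{equation}
where $\Lb^{\,n+1}$ is the arithmetic self-intersection number; see~\cite[Section 2.2]{Ch}. This is the most precise general estimate of which we are aware. It leaves open whether the lower order terms have any regular structure, that is, whether the Hilbert polynomial has an arithmetic counterpart for the number of small sections.

Our first theorem answers this question. Following~\cite{Ch}, we call $\Lb$ \emph{ample} if $\mathcal L$ is relatively ample, if the metric is smooth, invariant under conjugation and of positive curvature $\omega$, and if for large $k$ the lattice $H^0(\XX,\mathcal L^k)$ has a basis of sections of supremum norm less than one. The symbol $\simeq$ denotes a complete asymptotic expansion: for every $M$, finitely many terms give an error $O(k^{-M})$.

\begin{theorem}[Expansion of the arithmetic Hilbert--Samuel function]\label{t.arith}
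Assume that $\XX$ is regular and that $\Lb$ is ample. There exist real numbers $\alpha_j,\beta_j,r_j$ such that
\begin{equation*}
\hat h^0(k\Lb)\simeq\frac{\Lb^{\,n+1}}{(n+1)!}\,k^{n+1}+\sum_{j\geq0}(\alpha_j\log k+\beta_j)\,k^{n-j}+\sum_{j\geq0}r_j\,k^{\frac n2-j}.
\end{equation*}
One has $\alpha_0=-\frac n4\int_{\XX(\CC)}\omega^n/n!$, and the last series is absent if $\XX(\R)$ is empty.
\end{theorem}

In particular the number of small sections itself is determined up to a factor $1+O(k^{-M})$. This number is very close to the quotient of the volume of the unit ball of the supremum norm by the covolume of the lattice, both measured with an $L^2$ scalar product. The covolume is well understood: its complete expansion follows from~\cite{GS92} and from Finski's theorem on analytic torsion~\cite{Fi}; see also the recent works of K\"ohler~\cite{Ko1,Ko2}. The volume is not a spectral quantity, and it is the subject of our second theorem.

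\begin{theorem}[Expansion of the volume of the unit ball]\label{t.vol}
Let $L$ be a positive Hermitian line bundle on a compact complex manifold of dimension $n\geq1$, both equipped with a real structure. The logarithm of the volume of the set of real sections of $L^k$ of supremum norm at most one has a complete asymptotic expansion in the powers $k^{n-j}$ and $k^{n/2-j}$, $j\in\N$.
\end{theorem}

The normalization of the volume and the form of the coefficients are given in Section~\ref{s.main}. The result includes the case of complex sections on a manifold without real structure.

These volumes have been studied in complex geometry. Berman and Boucksom~\cite{BB} showed that the ratio of the volumes associated with two metrics is governed, at order $k^{n+1}$, by the Monge--Amp\`ere energy. Rates of convergence for weights of low regularity were obtained by Dinh, Ma and Nguy\^en~\cite{DMN} and, on curves, by Wu~\cite{Wu}. As in the proof of~\eqref{e.known}, the supremum norm is handled there by comparison with an $L^2$ norm. Even for smooth positive metrics the distortion between the two norms is a power of $k$, so that this comparison costs $k^n\log k$. For trigonometric polynomials, Kashin~\cite{Ka} determined the volume of the unit ball up to a factor exponential in the dimension. We know of no earlier result which identifies the term of order $k^n$.

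Our approach comes from statistical mechanics. We use the representation of covariances of Helffer and Sj\"ostrand~\cite{HS,NS}, whose quadratic form is the Hessian of the free energy along the displacement interpolations of McCann~\cite{Mc}. Dilating a field through a cutoff, at the price of the trace of the generator, is the device by which Dario~\cite[Appendix B]{Da} proves a Caccioppoli inequality for gradient Gibbs measures; we use it in Section~\ref{s.loc}. Cutoffs which depend on the configuration so as to respect a hard constraint are due to Richthammer~\cite{Ri}; see also~\cite{MP}. The integration by parts of Section~\ref{s.taylor} is a Ward identity, of the kind used for Coulomb gases in~\cite{AHM}.

\subsection{Notations and assumptions}

\subsubsection{Notations for the manifold}
We let $X$ be a compact complex manifold of pure dimension $n\geq1$, possibly disconnected, and $L$ a holomorphic line bundle with a smooth Hermitian metric, written locally $e^{-\phi}$. We assume that $\omega=\frac i{2\pi}\partial\bar\partial\phi$ is positive, and we normalize the associated Riemannian metric $g$ to be Euclidean when $\phi=|z|^2$. A real structure is an antiholomorphic involution $x\mapsto\bar x$ of $X$, lifted to an antilinear isometric involution of $L$. Its fixed locus $X(\R)$ is empty or a submanifold of real dimension $n$. Volumes are multiplicative under disjoint unions, so in the proofs we assume that the quotient of $X$ by the involution is connected.

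We use the measure $\mu:=(k\omega)^n/n!$ and the distance $\dist$ of the rescaled metric $kg$. We set $d(x,y):=\min(\dist(x,y),\dist(x,\bar y))$ and denote by $B(x,r)$ the closed balls for $d$. Their measure is at most $Cr^{2n}$, and at least $cr^{2n}$ if $r\leq1$. Integrals over $X$ are taken with respect to $\mu$ unless otherwise stated.

A \emph{normal chart} at $x$ consists of holomorphic coordinates centred at $x$ and of a frame of $L$ in which $\phi=|z|^2+O(|z|^3)$. We denote by $\phi_j$ the homogeneous part of degree $j$ of the Taylor series of $\phi$. We choose these charts on a ball of fixed radius, with bounds on the derivatives of $\phi$ which are uniform in $x$. At a real point we require that the real structure is the usual conjugation in the chart.

\subsubsection{Notations for sections}
We let $\HH$ be the real vector space of invariant holomorphic sections of $L^k$. Its dimension is $N=\dim_\CC H^0(X,L^k)\leq Ck^n$. We write $s\bar s'$ for the pointwise Hermitian product and equip $\HH$ with the scalar product $\langle s,s'\rangle:=\int\Re(s\bar s')$, with its norm $\|\cdot\|$ and with its Lebesgue measure $\vol$. The object of study is
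\begin{equation*}
\B:=\{s\in\HH\ :\ \|s\|_\infty\leq1\}.
\end{equation*}
The symbols $\nabla$ and $\divg$ always refer to the variable $s$. If $u$ is a vector field on $\HH$ and $\partial_i$ are the derivatives along an orthonormal basis, then $|\nabla u|^2:=\sum_i|\partial_iu|^2$ is a function on $\HH\times X$.

\subsubsection{Convention for constants and exponents}
The integer $k$ is large. The constants $c,C>0$ may depend on the geometric data and on the fixed parameters of the statement under consideration, but not on $k$ or on points of $X$. A quantity is \emph{negligible} if it is $O(k^{-M})$ for every $M$.

\subsection{Main result}\label{s.main}
The precise form of Theorem~\ref{t.vol} is the following.

\begin{mainvol}
There exist smooth functions $\mathbf a_j$ on $X$ and real numbers $r_j$ such that
\begin{equation}\label{e.main}
\log\vol\B\simeq\sum_{j\geq0}k^{n-j}\int_X\mathbf a_j\,\frac{\omega^n}{n!}+\sum_{j\geq0}r_j\,k^{\frac n2-j}.
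\end{equation}
Each $\mathbf a_j$ is a polynomial, depending only on $n$ and $j$, in the curvature of $g$ and its covariant derivatives. The function $\mathbf a_0$ is constant and $\mathbf a_1$ is a multiple of the scalar curvature. The numbers $r_j$ vanish if $X(\R)$ is empty, and $r_0=\rho_n\vol_g(X(\R))$, where $\rho_n$ depends only on $n$.
\end{mainvol}

\begin{remark}
Let $Y$ be a polarized manifold without real structure. Real sections on $X=Y\sqcup\overline Y$ are the same as complex sections on $Y$, with the $L^2$ norm multiplied by $\sqrt2$. The logarithm of the volume of the unit ball of $H^0(Y,L^k)$ thus has an expansion in integer powers of $k$, whose first two coefficients are topological. For a connected curve of genus $\gamma$, the volume is equivalent to $c_1^{\,k\deg L}c_2^{\,1-\gamma}$, with two absolute constants. In any dimension, the ratio of the volumes of the unit balls of two positive metrics equals the ratio for the corresponding $L^2(\mu)$ balls, up to a factor $\exp(O(k^{n-2}))$.
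\end{remark}

\begin{remark}
Take $\XX=\mathbb P^1_\Z$ with the Fubini--Study metric. The monomials are orthogonal, with squared norms $k/\big((k+1)\binom kj\big)$. By Stirling's formula, there are absolute constants $c_0>0$ and $c_1,c_2\in\R$ such that, for each $R>1$, the number of binary forms of degree $k$ with integer coefficients which are bounded by $R^k$ on the unit sphere of $\CC^2$ is equivalent to
\begin{equation*}
c_0\,R^{k(k+1)}\,k^{-\frac k4-\frac16}\exp\Big(\frac{k^2}4+c_1k+c_2\sqrt k\Big).
\end{equation*}
\end{remark}

\begin{remark}
The universal constants are obtained as limits of finite dimensional integrals. We do not evaluate them, and in particular we do not claim that $\rho_n\neq0$.
\end{remark}

\subsection{Strategy of the proof}
We interpolate between the uniform measure on $\B$ and a Gaussian measure, and write $\log\vol\B$ as the integral of a density $b_k$ built from the expectations of $|s(x)|^2$. We then prove for $b_k$ an analogue of the diagonal expansion of the Bergman kernel~\cite{Ze,MMbook}. Two properties are needed.

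The first one is locality: up to a negligible error, $b_k(x)$ can be computed in a space of polynomials of degree $k^a$, for any small $a>0$. The difficulty is that the uniform measure is not uniformly log-concave. We recover coercivity from the curvature of $\partial\B$.

The second one is a Taylor expansion with respect to the weight $\phi$, although the supremum norm is not a smooth function of it. At a maximum point of $|P|e^{-|z|^2/2}$ one has $\bar z=\partial P/P$. To first order, a change of weight can therefore be traded for a holomorphic change of $P$. Both arguments rest on the fact that $|s|$ rarely comes close to $1$ at many nearby places.

\subsection{Outline of the paper}
Section~\ref{s.prelim} gathers estimates on the Bergman projection and on log-concave measures. Locality is proved in Section~\ref{s.loc} and the Taylor expansion in Section~\ref{s.taylor}. The two theorems are deduced in Section~\ref{s.proofs}. Appendix~\ref{s.app} contains two elementary lemmas on polynomials.

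\section{Preliminaries}\label{s.prelim}

\subsection{The Bergman projection and some of its properties}
Let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto $H^0(X,L^k)$ and $\Pi(x,y)$ its kernel. We use three classical facts, written here in the rescaled metric. The first two are the off-diagonal estimate~\cite{MM} and the Kodaira--H\"ormander inequality for smooth sections~\cite[Chapter 1]{MMbook}:
\begin{equation}\label{e.berg}
|\Pi(x,y)|\leq Ce^{-c\dist(x,y)},\qquad\|f-\Pi f\|\leq C\|\bar\partial f\|.
\end{equation}
The third one is the \emph{Cauchy estimate}: if $s$ is holomorphic on a ball of radius $1$, then on the concentric ball of radius $\frac12$ the supremum and the Lipschitz constant of $|s|$ are at most $C$ times the $L^2$ norm of $s$ on the larger ball.

For an invariant function $\chi:X\to[0,1]$, the operator $T_\chi s:=\Pi(\chi s)$ acts on $\HH$ and satisfies $0\leq T_\chi\leq1$. An orthonormal basis $(e_i)$ of $\HH$ is also an orthonormal basis of $H^0(X,L^k)$. Hence $\sum_i|e_i(x)|^2=\Pi(x,x)\leq C$ and $\tr T_\chi\leq C\int\chi$.

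\begin{lemma}\label{l.comm}
There exists $\ell\geq100$, independent of $k$, such that the functions $\chi_x:=e^{-d(x,\cdot)/\ell}$ have the following property. If $j\in\{1,2\}$ and $s\in\HH$ satisfies $|s|\leq\chi_x^{1-j}$, then $|T_{\chi_x^j}s-\chi_x^js|\leq\chi_x/100$.
\end{lemma}

\begin{proof}
The difference at $y$ is $\int\Pi(y,z)(\chi_x^j(z)-\chi_x^j(y))s(z)\,d\mu(z)$. With $r=\dist(y,z)$, the integrand is at most $C\ell^{-1}\chi_x(y)\,re^{3r/\ell-cr}$.
\end{proof}

The value of $\ell$ is fixed from now on.

\subsection{A formula for the volume}
If $K$ is the unit ball of a norm on a space of dimension $N$ and $q$ is a nonnegative quadratic form, then a change of variables gives
\begin{equation}\label{e.dil}
\int_{tK}e^{-q}\leq t^N\int_Ke^{-q}\qquad(t\geq1).
\end{equation}
This has the following immediate consequence.

\begin{lemma}\label{l.stab}
Let $\eta\leq1/(2N)$. Consider two norms and two nonnegative quadratic forms such that $|\|s\|_2-\|s\|_1|\leq\eta\|s\|_1$ and $|q_2(s)-q_1(s)|\leq\eta\|s\|_1^2$. The probability measures proportional to $\indc_{\{\|s\|_i\leq1\}}e^{-q_i}$ are at total variation distance at most $CN\eta$.
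\end{lemma}

For $\tau\geq0$, we let $\E_\tau$ be the expectation for the probability measure proportional to $\indc_\B e^{-\tau\|s\|^2}$ on $\HH$. We write $\E^E_\tau$ when $\HH$ is replaced by a subspace $E$.

\begin{lemma}\label{l.formula}
One has $\log\vol\B=\int_Xb_k$, where
\begin{equation*}
b_k(x):=\lim_{T\to\infty}\Big(\int_0^T\E_\tau|s(x)|^2\,d\tau+T\log\Big(\frac\pi T\Big)\E_T|s(x)|^2\Big).
\end{equation*}
For $T\geq\frac12\log^2k$, the expression in parentheses differs from its limit by a negligible amount.
\end{lemma}

\begin{proof}
Under the Gaussian measure proportional to $e^{-\tau\|s\|^2}$, the squared $L^2$ norm of $s$ on a unit ball is a nonnegative quadratic form of mean at most $C/\tau$. By the Cauchy estimate and a union bound, $\B^c$ has probability at most $Ck^ne^{-c\tau}$. For $\tau\geq\frac12\log^2k$ we obtain
\begin{equation*}
\E_\tau|s(x)|^2=\frac{\Pi(x,x)}{2\tau}+O(k^ne^{-c\tau}),\qquad\log\int_\B e^{-\tau\|s\|^2}=\frac N2\log\frac\pi\tau+O(k^ne^{-c\tau}).
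\end{equation*}
The derivative in $\tau$ of the last logarithm is $-\E_\tau\|s\|^2$, and $\int\Pi(x,x)=N$. The lemma follows.
\end{proof}

\subsection{A packing lemma}
The next statement is our tool to show that a constraint is seldom almost saturated at many places at once.

\begin{lemma}\label{l.pack}
Let $\mathsf N$ be a norm and $\mathsf N_1,\ldots,\mathsf N_m\leq\mathsf N$ be seminorms. Let $A_1,\ldots,A_m$ be linear operators of norm at most $H$, with $H\geq1$, such that
\begin{equation*}
\sum_i\mathsf N_j(A_is-\delta_{ij}s)\leq\tfrac1{10}\mathsf N(s)\qquad\text{for all $j$ and $s$.}
\end{equation*}
Let $\delta\leq\frac1{30}$, $t_0\leq(20m^2H^2)^{-1}$ and $\mathcal A:=\{\mathsf N\leq1,\ \min_j\mathsf N_j\geq1-3\delta\}$. Set $\Phi_t:=1-\sum_it_iA_i$. Then the sets $\Phi_t\mathcal A$, for $t\in[0,t_0]^m\cap9\delta\Z^m$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Assume that $\Phi_ts=\Phi_{t'}s'$ with $s,s'\in\mathcal A$. By symmetry we may assume that $\Delta:=\max_i|t_i-t_i'|$ equals $t_j-t'_j$. We have $\Phi_t(s-s')=w$, where $w:=\sum_i(t_i-t_i')A_is'$. The norm of $\Phi_t^{-1}-1$ is at most $2mHt_0$, so that $\mathsf N(s-s'-w)\leq\Delta/10$. Moreover $\mathsf N_j(w-\Delta s')\leq\Delta/10$. Therefore
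\begin{equation*}
1\geq\mathsf N_j(s)\geq(1+\Delta)(1-3\delta)-\Delta/5\geq1-3\delta+7\Delta/10.
\end{equation*}
This gives $\Delta<9\delta$, and thus $t=t'$.
\end{proof}

\subsection{The Helffer--Sj\"ostrand equation}
We need the following standard result, for which we refer to~\cite{HS,NS} and, for the gradient bound, to~\cite[Chapter 3]{BGL}.

\begin{proposition}\label{p.HS}
Let $V$ be a polynomial on a Euclidean space with $\nabla^2V\geq2\tau>0$, let $\E$ be the expectation for the probability measure proportional to $e^{-V}$, and let $f$ be smooth and bounded together with its derivatives. There exists a smooth vector field $u$, with $\|u\|\leq\sup\|\nabla f\|/(2\tau)$ and $\nabla u$ square integrable, such that $\mathrm{Cov}(f,f')=\E\langle u,\nabla f'\rangle$ for every polynomial $f'$, and
\begin{equation}\label{e.HS}
\E\Big[\sum_i\langle\partial_iu,\partial_iw\rangle+\nabla^2V(u,w)\Big]=\E\langle\nabla f,w\rangle
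\end{equation}
for every bounded, locally Lipschitz vector field $w$ with square integrable gradient.
\end{proposition}

The field $u$ is the gradient of the solution of $-\Delta\varphi+\langle\nabla V,\nabla\varphi\rangle=f-\E f$.

\section{Localization of the Gibbs measure}\label{s.loc}

The purpose of this section is to express $\E_\tau|s(x)|^2$ in terms of the geometry near $x$. We first show that sections which are very small near $x$ can be discarded, and then choose a convenient complement to them.

\subsection{Decay of the influence of distant sections}

\begin{proposition}[Localization]\label{p.loc}
Let $a\in(0,\frac14)$, $M\in\N$, $R:=k^a$ and $x_0\in X$. Let $E\subseteq\HH$ be a subspace such that every $s\in E^\perp$ satisfies $|s|\leq e^{-R}\|s\|$ on $B(x_0,R)$. Then, for each $\tau\in[0,k]$,
\begin{equation*}
\big|\E_\tau|s(x_0)|^2-\E^E_\tau|s(x_0)|^2\big|\leq Ck^{-M},
\end{equation*}
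where $C$ does not depend on $E$, $x_0$ or $\tau$.
\end{proposition}

\begin{proof}
The argument has five steps.
\begin{itemize}
\item In Step 1, we replace the constraint by a steep potential and penalize the component of $s$ in $E^\perp$.
\item In Step 2, we show that the points where $|s|$ is close to $1$ do not form long chains.
\item In Step 3, we prove that the quadratic form in~\eqref{e.HS} is locally coercive, uniformly as $\tau\to0$.
\item In Step 4, we prove a Caccioppoli inequality and iterate it.
\item In Step 5, we integrate with respect to the strength of the penalization.
\end{itemize}

\medskip
\textit{Step 1.} Set $p:=k^{4(M+n+1)}$ and $\eta:=p^{-1/2}$. By Lemma~\ref{l.stab} we may assume that $\tau\geq1/p$. Let $Q$ be the orthogonal projection on $E^\perp$. For $\sigma\in[0,p]$, define
\begin{equation*}
W(s):=\int|s|^{2p},\qquad q(s):=\tau\|s\|^2+\sigma\|Qs\|^2,\qquad V:=W+q.
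\end{equation*}
In this proof, $\P$ and $\E$ refer to the probability measure proportional to $e^{-V}$. All estimates are uniform in $\sigma$. The Cauchy estimate and the dilation $s\mapsto2^{1/2p}s$ give respectively
\begin{equation}\label{e.W}
cp^{-2n}\|s\|_\infty^{2p}\leq W(s)\leq Ck^n\|s\|_\infty^{2p},\qquad\E e^{W/2}\leq2^{N/2p}\leq2.
\end{equation}
Thus $W$ is negligible on $(1-\eta)\B$, while the event $\{W\leq k\}$ is contained in $(1+\eta)\B$ and its complement has negligible probability. By~\eqref{e.dil},
\begin{equation}\label{e.Z}
\int_\HH e^{-V}\geq(1-CN\eta)\int_{(1+\eta)\B}e^{-q}.
\end{equation}
It follows that $\P$ is at total variation distance at most $CN\eta$ from the probability measure proportional to $\indc_\B e^{-q}$.

Let $f(s):=F(|s(x_0)|^2)$, where $F$ is smooth, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. Let $u$ be the field given by Proposition~\ref{p.HS}. With $\beta:=2p|s|^{2p-2}$, we have $\langle\nabla W,w\rangle=\int\beta\Re(s\bar w)$ and $\nabla^2W(u,w)=\int\mathsf h(u,w)$, where
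\begin{equation*}
\mathsf h(u,w):=\beta\Re(u\bar w)+4p(p-1)|s|^{2p-4}\Re(s\bar u)\Re(s\bar w).
\end{equation*}
We define the energy density
\begin{equation*}
\mathsf e:=|\nabla u|^2+\mathsf h(u,u)+2\tau|u|^2\ \geq\ |\nabla u|^2+(\beta+2\tau)|u|^2.
\end{equation*}
We have $\|u\|\leq k^C$, and~\eqref{e.HS} with $w=u$ gives $\E\int\mathsf e\leq k^C$.

\medskip
\textit{Step 2.} Fix an integer $m$, to be chosen in Step 5, and set
\begin{equation*}
\delta:=R^{-1/2},\qquad\Lambda:=\log^2k,\qquad\Lambda':=10m\Lambda.
\end{equation*}
Fix a maximal $1$-separated set for $d$. A \emph{chain} is a family of $m$ points $x_j$ of this set which lie in $B(x_0,R/2)$ and whose mutual distances are between $\Lambda$ and $\Lambda'$. It is \emph{active} if $\sup_{B(x_j,1)}|s|\geq1-2\delta$ for each $j$. Let $\GG$ be the event that $W\leq k$ and that no chain is active. We claim that
\begin{equation}\label{e.G}
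\P(\GG^c)\leq C_m\,k^n(\Lambda^{2n}\delta)^m.
\end{equation}
There are at most $C_mk^n\Lambda^{2nm}$ chains, so we fix one of them. Let $\mathsf N$ and $\mathsf N_j$ be the suprema of $|s|/(1+\eta)$ on $X$ and on $B(x_j,1)$, and let $A_i:=T_{\chi_{x_i}}$. By Lemma~\ref{l.comm}, the assumptions of Lemma~\ref{l.pack} hold with $H=2$. We take $t_0$ to be a small constant depending on $m$.

By Lemma~\ref{l.comm} again, $\Phi_t$ does not increase $\|s\|_\infty$. It does not increase $\|s\|$, and $\det\Phi_t\geq\frac12$ because $\tr A_i\leq C$. The norm of $QA_i$ is negligible: in $\langle QA_is,s'\rangle=\int\chi_{x_i}\Re(s\,\overline{Qs'})$, the factor $Qs'$ is negligible inside $B(x_0,R)$ and the factor $\chi_{x_i}$ is negligible outside. Hence
\begin{equation*}
\int_{\Phi_t\mathcal A}e^{-q}\geq\frac13\int_{\mathcal A}e^{-q}.
\end{equation*}
At least $(t_0/9\delta)^m$ of the sets $\Phi_t\mathcal A$ are disjoint subsets of $(1+\eta)\B$. With~\eqref{e.Z}, this gives $\P(\mathcal A)\leq C_m\delta^m$. If $W\leq k$ and the chain is active then $s\in\mathcal A$, and~\eqref{e.G} follows.

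We write $\E'[Y]:=\E[\indc_\GG Y]$. We denote by $\err$ any quantity bounded by the sum of a negligible term and of $k^C\P(\GG^c)^{1/4}$, \emph{where the exponent $C$ does not depend on $m$}. By~\eqref{e.W} and H\"older's inequality, every contribution of $\GG^c$ which is discarded below is of this form. Indeed it is bounded by $\E[\indc_{\GG^c}Y(1+\|\nabla u\|)]$ for a random variable $Y$ with $\E Y^4\leq k^C$.

\medskip
\textit{Step 3.} We prove that, for each $x\in B(x_0,R/4)$,
\begin{equation}\label{e.coer}
\E'|u(x)|^2\leq C\,\E'\int\chi_x\mathsf e+\err.
\end{equation}
First let $x\in B(x_0,R/2)$, and write $\chi:=\chi_x$ and
\begin{equation*}
\rho:=|u(x)|,\qquad\psi_x:=\big(\rho-\tfrac12\|\chi u\|_\infty\big)_+,\qquad\Gamma^2:=\int\chi^2|\nabla u|^2.
\end{equation*}
Fix a constant $\lambda\geq1+\tr T_\chi$. We define a locally Lipschitz vector field $v$, equal to $0$ where $\psi_x=0$, by
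\begin{equation*}
v:=\psi_x^2e^{\lambda\vartheta}w,\qquad w:=\frac5\rho T_{\chi^2}u-T_\chi s,\qquad\vartheta:=\frac1\rho\Re\big(s(x)\overline{u(x)}\big).
\end{equation*}
The field $w$ shrinks $s$ near $x$ and pushes it in the direction of $u$. We estimate on $\GG$ the two sides of the identity $\E\divg v=\E\langle\nabla V,v\rangle$. On $\GG\cap\{\psi_x>0\}$ we have $|s|\leq2$ and $|u|\leq2\rho/\chi$, so that Lemma~\ref{l.comm} gives
\begin{equation}\label{e.w}
\big|w-5\chi^2u/\rho+\chi s\big|\leq\chi/8,\qquad|w|\leq13\chi.
\end{equation}

The terms of $\divg v$ in which $u$ is not differentiated add up to
\begin{equation*}
\psi_x^2e^{\lambda\vartheta}\Big(\frac\lambda\rho\Re\big(w(x)\overline{u(x)}\big)-\tr T_\chi\Big)\geq\psi_x^2e^{\lambda\vartheta}(2\lambda-\tr T_\chi)\geq c\psi_x^2.
\end{equation*}
The other terms are bounded by $C\psi_x\Gamma$. To see this, note that the Cauchy estimate gives $\|\chi\partial_{w'}u\|_\infty\leq C\|w'\|\Gamma$ for every direction $w'$. This controls the derivatives of $u(x)$ and of $\|\chi u\|_\infty$ in the directions $w$ and $T_{\chi^2}u/\rho$, whose norms are bounded. Moreover
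\begin{equation*}
|\divg T_{\chi^2}u|=\Big|\sum_i\int\chi^2\Re(\partial_iu\,\bar e_i)\Big|\leq C\Gamma,
\end{equation*}
and each factor $1/\rho$ is compensated by $\psi_x\leq\rho$.

We turn to $\langle\nabla V,v\rangle$. Where $|s|<\frac12$, the function $\beta$ is negligible. Where $|s|\geq\frac12$, the estimate~\eqref{e.w} gives
\begin{equation*}
\Re(s\bar w)\leq|s|\big(5\chi^2|u|/\rho-\chi/4\big)\leq50\chi^3|u|^2/\rho^2.
\end{equation*}
Next, $\psi_x^2\,\tau|\langle s,w\rangle|\leq C\tau\rho^2\leq C\tau\int\chi^2|u|^2$. Finally $\sigma\langle Qs,w\rangle$ is negligible, by the assumption on $E$ and because $|w|\leq13\chi$. Thus $\langle\nabla V,v\rangle\leq C\int\chi^2\mathsf e$ up to a negligible term. By Young's inequality, we obtain
\begin{equation}\label{e.psi}
\E'\psi_x^2\leq C\,\E'\int\chi_x^2\mathsf e+\err.
\end{equation}

Now let $x\in B(x_0,R/4)$ and let $x'$ be a maximum point of $\chi_x|u|$. By the triangle inequality, $\chi_{x'}|u|\leq|u(x')|$ on $X$. By the Cauchy estimate, $\psi_y\geq|u(x')|/4$ for all $y\in B(x',c)$. Therefore
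\begin{equation*}
|u(x)|^2\leq\chi_x(x')^2|u(x')|^2\leq C\int\chi_x(y)^2\psi_y^2\,d\mu(y).
\end{equation*}
The points $y\notin B(x_0,R/2)$ make a negligible contribution. For the others we use~\eqref{e.psi} and the bound $\int\chi_x(y)^2\chi_y^2\,d\mu(y)\leq C\chi_x$. This proves~\eqref{e.coer}.

\medskip
\textit{Step 4.} Set $\mathcal E(r):=\E'\int_{X\setminus B(x_0,r)}\mathsf e$. We prove that, for $\Lambda'\leq r\leq R/5$,
\begin{equation}\label{e.cacc}
\mathcal E(r+2\Lambda')\leq C\delta^{-1}\big(\mathcal E(r-\Lambda')-\mathcal E(r+2\Lambda')\big)+\err.
\end{equation}
Since $\mathsf h$ can be very large, we need a cutoff which is constant near the points where $|s|$ is close to $1$. Define
\begin{gather*}
\xi(s,y):=\min\Big\{1,\ \max\Big\{0,\ r+1-d(x_0,y),\ \delta^{-1}\Big(\sup_{B(y,\Lambda)}|s|-1+2\delta\Big)\Big\}\Big\},\\
\theta(s,y):=1-\sup_\gamma\min_{z\in\gamma}\xi(s,z),
\end{gather*}
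where $\gamma$ ranges over the continuous paths from $\{x_0,\bar x_0\}$ to $y$. The function $\theta$ is invariant and continuous in $y$, takes values in $[0,1]$, and has the following properties.
\begin{enumerate}
\item It vanishes on $B(x_0,r)$, and it is $C/\delta$-Lipschitz in $s$.
\item If $|s(y)|\geq1-\delta$, then $\theta(s,\cdot)$ is constant on $B(y,\Lambda)$, because $\xi=1$ there.
\item If $s\in\GG$, then $\theta=1$ outside $B(x_0,r+\Lambda')$.
\end{enumerate}
To check (3), assume that a path on which $\xi>0$ leaves $B(x_0,r+\Lambda')$ and ends there. Let $z_0$ be its last point in $B(x_0,r+1)$, and let $z_1,\ldots,z_m$ be later points with $d(z_0,z_j)=4j\Lambda$. Within distance $\Lambda$ of each $z_j$ there is a point where $|s|\geq1-2\delta$. The nearest points of the separated set form an active chain.

We take $w=T_\theta u$ in~\eqref{e.HS} and examine each term on $\GG$. Let $S:=B(x_0,r+\Lambda')\setminus B(x_0,r)$. By (1) and (3), $\nabla\theta$ vanishes almost everywhere on $\GG\times(X\setminus S)$, so that
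\begin{equation*}
\sum_i\langle\partial_iu,\partial_iw\rangle=\sum_i\int\Re\big(\partial_iu\,\overline{\partial_i(\theta u)}\big)\geq\int\theta|\nabla u|^2-\frac C\delta\int_S|u||\nabla u|.
\end{equation*}
Where $|s|<1-\delta$, the form $\mathsf h$ is negligible since $p\delta\geq k$. Elsewhere $w-\theta u$ is negligible by (2) and~\eqref{e.berg}, and the norm of $\mathsf h$ is at most $k^C$ by~\eqref{e.W}. Thus $\int\mathsf h(u,w)-\int\theta\,\mathsf h(u,u)$ is negligible. We also have
\begin{equation*}
\langle u,w\rangle=\int\theta|u|^2,\qquad\langle Qu,w\rangle=\|Qu\|^2-\int(1-\theta)\Re(Qu\,\bar u),
\end{equation*}
and the last integral is negligible by (3). Finally $|\langle\nabla f,w\rangle|\leq C|w(x_0)|$ is negligible by (1). On $\GG^c$ we drop the nonnegative term $\int\theta|\nabla u|^2$, and the other terms contribute $\err$. Altogether,
\begin{equation*}
\mathcal E(r+\Lambda')\leq\frac C\delta\,\E'\int_S\big(|u|^2+|\nabla u|^2\big)+\err.
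\end{equation*}
Integrating~\eqref{e.coer} over $S$ yields~\eqref{e.cacc}.

We now fill the hole, as in~\cite{Wi}: the inequality~\eqref{e.cacc} implies $\mathcal E(r+2\Lambda')\leq(1-c\delta)\mathcal E(r-\Lambda')+\err$. It can be iterated $R/(20\Lambda')$ times, and $\exp(-c\delta R/\Lambda')$ is negligible. Hence $\mathcal E(R/4)\leq\err$.

\medskip
\textit{Step 5.} By Proposition~\ref{p.HS}, we have $\frac d{d\sigma}\E f=-2\E\langle u,Qs\rangle$. The section $Qs$ is negligible on $B(x_0,R/4)$, and $|u|^2\leq p\,\mathsf e$. Therefore
\begin{equation*}
\Big|\frac d{d\sigma}\E f\Big|\leq k^C\mathcal E(R/4)^{1/2}+\err.
\end{equation*}
By~\eqref{e.G}, this is at most $k^{-M}/p$ if $m$ is chosen large enough. So the values of $\E f$ at $\sigma=0$ and at $\sigma=p$ differ by at most $k^{-M}$.

By Step 1, the first value is $\E_\tau|s(x_0)|^2+O(k^{-M})$, and the second one may be computed with the measure $\indc_\B e^{-q}$. Write $s=s'+s''$ with $s'\in E$ and $s''\in E^\perp$. The integral of $e^{-\tau\|s'\|^2}$ over the slice $\{s':s'+s''\in\B\}$ is an even function of $s''$, log-concave by Pr\'ekopa's theorem, and thus maximal at $0$. If $\|s''\|\leq p^{-1/4}$, the slice lies between the two sets $(1\pm Cp^{-1/4})\B\cap E$. The event $\|s''\|>p^{-1/4}$ is negligible for the Gaussian measure on $E^\perp$ proportional to $e^{-(\tau+p)\|s''\|^2}$. By~\eqref{e.dil}, the second value is therefore $\E^E_\tau|s(x_0)|^2+O(Np^{-1/4})$. This proves the proposition.
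\end{proof}

\subsection{Reduction to a space of polynomials}\label{s.model}
Let $D$ be a large integer and $U:=\{z\in\CC^n:|z|\leq4\sqrt D\}$. We consider two local models. In the \emph{complex model}, $\PP$ is the space of complex polynomials of degree at most $D$, seen as a real vector space, and $\varsigma=2$. In the \emph{real model}, the coefficients are real, $\varsigma=1$, and all weights are invariant under conjugation. For a real function $\eta$ which is small in $C^2(U)$, we set
\begin{equation*}
|P|_\eta:=|P|e^{-(|z|^2+\eta)/2},\qquad\|P\|_\eta:=\max_U|P|_\eta,\qquad q_\eta(P):=\frac\varsigma{\pi^n}\int_U|P|_\eta^2\det(1+\partial\bar\partial\eta)\,dz.
\end{equation*}
We denote by $G(\eta,y,\tau)$ the mean of $|P|_\eta(y)^2$ for the probability measure on $\PP$ proportional to $\indc_{\{\|P\|_\eta\leq1\}}e^{-\tau q_\eta}$. The maximum principle gives $|P(z)|\leq(|z|/\sqrt D)^D\max_{|w|=\sqrt D}|P(w)|$ for $|z|\geq\sqrt D$, and hence
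\begin{equation}\label{e.BW}
|P|_0(z)\leq\|P\|_0\,e^{-(|z|-\sqrt D)^2/2}\qquad(|z|\geq\sqrt D).
\end{equation}

Set $\ep:=k^{-1/2}$. Given a normal chart, we identify $z\in U$ with the point of coordinates $\ep z$. The weight of $L^k$ becomes $|z|^2+\eta$, where $\eta(z):=\ep^{-2}\phi(\ep z)-|z|^2$.

\begin{proposition}\label{p.model}
Let $a\in(0,\frac1{10}]$ and $k^{a/3}\leq D\leq k^a$. Consider a normal chart at $x$. Use the real model if $x\in X(\R)$, and the complex model if $\dist(x,\bar x)\geq10\sqrt D$. In both cases $\E_\tau|s(y)|^2-G(\eta,y,\tau)$ is negligible, uniformly in $|y|\leq\sqrt D/4$ and $\tau\in[0,k]$.
\end{proposition}

\begin{proof}
The function $\eta$ tends to $0$ in $C^2(2U)$, so that $\dist$ is asymptotically Euclidean on $U$. Let $\zeta$ be a radial cutoff supported in $U$, equal to $1$ for $|z|\leq3\sqrt D$, with bounded gradient. By~\eqref{e.BW} and~\eqref{e.berg}, the $L^2$ norm of $\Pi(\zeta P)-\zeta P$ is at most $e^{-cD}\|P\|_0$. The same bound holds for its supremum norm. For this, apply the Cauchy estimate to the difference where $|z|\leq2\sqrt D$, and to $\Pi(\zeta P)$ elsewhere.

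Let $\iota P:=\Pi(\zeta P)$ in the real case, and let $\iota P$ be the sum of $\Pi(\zeta P)$ and of its conjugate in the complex case. In the latter case $U$ is disjoint from its conjugate. Thus $\iota$ is an isomorphism from $\PP$ onto a subspace $E\subseteq\HH$. Under $\iota$, the quantities $\|s\|_\infty$, $\|s\|^2$ and $|s(y)|$ agree with $\|P\|_\eta$, $q_\eta(P)$ and $|P|_\eta(y)$ up to negligible errors. By Lemma~\ref{l.stab}, the difference $\E^E_\tau|s(y)|^2-G(\eta,y,\tau)$ is negligible.

To apply Proposition~\ref{p.loc} at the point $y$, with the exponent $a/7$, it is enough to prove that
\begin{equation}\label{e.perp}
|s(y')|\leq e^{-c\sqrt D}\|s\|\qquad\text{for }s\in E^\perp\text{ and }|y'|\leq\sqrt D/2.
\end{equation}
In both cases, such a section $s$ is orthogonal for the Hermitian product to $\zeta P$, for every complex polynomial $P$ of degree at most $D$. Let $F$ be the holomorphic function which represents $\Pi(\cdot,y')$ on $U$, and let $P$ be its Taylor polynomial of degree $D$. By~\eqref{e.berg}, we have $|F|_0\leq e^{-c\sqrt D}$ on each sphere of $U$ of radius at least $\sqrt D$ centred at $0$. By Cauchy's formula, each homogeneous component of $F$ obeys the same bound. Hence $|F-P|_0\leq(D+2)e^{-c\sqrt D}$ for $|z|\geq\sqrt D$. This bound extends to $|z|\leq\sqrt D$ by the Schwarz lemma, since $r^De^{-r^2/2}$ increases on $[0,\sqrt D]$. It follows that $\|\Pi(\cdot,y')-\zeta P\|\leq e^{-c\sqrt D}$, which implies~\eqref{e.perp}.
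\end{proof}

\section{Taylor expansion of the local model}\label{s.taylor}

This section concerns only the models of Section~\ref{s.model}. The weight $\eta$ is now a real-valued polynomial of degree at most $J$ in $(z,\bar z)$, and $|\eta|$ is the norm of its vector of coefficients. The large parameter is denoted by $\kappa$.

\begin{proposition}[Polynomial approximation]\label{p.taylor}
For all $J,M\in\N$, there exist $a\in(0,\frac1{10}]$, $J'\in\N$ and $C<\infty$ such that the following holds for $\kappa\geq C$, $\kappa^{a/2}\leq D\leq\kappa^a$, $0\leq\tau\leq\log^2\kappa$ and $|y|\leq\sqrt D$. On the set $|\eta|+|y'|\leq\kappa^{-1/3}$, the function $(\eta,y')\mapsto G(\eta,y+y',\tau)$ is within $C\kappa^{-M}$ of a polynomial of degree at most $J'$, whose coefficients are continuous in $(y,\tau)$.
\end{proposition}

\begin{proof}
Set $\delta:=\kappa^{-1/100}$ and $m:=200(M+1)$. The exponent $a$ is chosen last. We take it so small that Lemma~\ref{l.interp} applies whenever it is invoked, and that $D^C\log^2\kappa=o(\delta^{-c})$ for the finitely many pairs of constants $(C,c)$ which occur below. None of these constants depends on $a$.

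We have $\dim\PP\leq D^C$ and $\sup_U|\eta|\leq\delta^2$, and the norms $\|\cdot\|_0$ and $q_0^{1/2}$ are comparable up to a factor $D^C$. Let $\gamma$ be the multiple of the measure $e^{-\tau q_0}dP$ for which the unit ball of $\|\cdot\|_0$ has mass $1$. We proceed in three steps.
\begin{itemize}
\item In Step 1, we show that for most polynomials the set where $|P|_0$ is almost maximal is covered by a bounded number of small balls.
\item In Step 2, we construct a vector field on $\PP$ which compensates the change of weight for these polynomials.
\item In Step 3, we integrate by parts along this field and iterate.
\end{itemize}

\medskip
\textit{Step 1.} Set $c_0:=1/(20n)$ and $c_1:=c_0/(5m)$. For $P\neq0$, let
\begin{equation*}
Z(P):=\{z\in U:|P|_0(z)\geq(1-2\delta)\|P\|_0\}.
\end{equation*}
By~\eqref{e.BW}, this set lies in $\{|z|\leq\sqrt D+1\}$. We call $P$ \emph{regular} if $Z(P)$ is contained in the $\delta^{c_1}$-neighbourhood of a set $S\subseteq Z(P)$ of at most $2m$ points, invariant under conjugation in the real model. The other polynomials form a cone $\mathcal C$. With $\Sigma:=\{1-\delta\leq\|P\|_0\leq1\}$, we claim that
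\begin{equation}\label{e.irreg}
\gamma(\mathcal C\cap\Sigma)\leq\delta^{m/2}.
\end{equation}

If $P\in\mathcal C$, then $Z(P)$ contains $m$ points at mutual distances at least $\delta^{c_1}$, where distances are taken modulo conjugation in the real model. We move them by at most $\delta^{c_0}$ to points $z_1,\ldots,z_m$ of a fixed grid. There are at most $(D^C\delta^{-2nc_0})^m$ possible outcomes, and we fix one of them. Let $\mathsf N:=\|\cdot\|_0$ and let $\mathsf N_j(P)$ be the maximum of $|P|_0$ on $\{|z-z_j|\leq\delta^{c_0}\}$. If $P\in\Sigma$, then $P$ belongs to the set $\mathcal A$ of Lemma~\ref{l.pack}.

There are polynomials $g_i$, with real coefficients in the real model, such that $g_i(z_j)=\delta_{ij}$ and such that $g_i$ and its first derivatives are bounded on $U$ by $D^C\delta^{-4mc_1}=D^C\delta^{-4c_0/5}$. In the complex model we take a product of $m-1$ affine factors. In the real model we take a product $h$ of $2m-2$ affine factors which is equal to $1$ at $z_i$ and vanishes at $z_j$ and $\bar z_j$ for $j\neq i$, and we set $g_i(z):=1-(1-h(z))(1-\overline{h(\bar z)})$.

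Let $I$ be the operator of Lemma~\ref{l.interp} for the exponent $c_0$ and the points $z_j$, together with their conjugates in the real model. Define $A_iP:=I(g_iP)$. Then $A_i$ has norm at most $H:=\delta^{-2c_0}$, and $\mathsf N_j(A_iP-\delta_{ij}P)=o(\|P\|_0)$. We apply Lemma~\ref{l.pack} with $t_0:=\delta^{5c_0}$. The norm of $\Phi_t-1$ is at most $m\delta^{3c_0}$. Hence $\gamma(\Phi_t\mathcal A)\geq\gamma(\mathcal A)/2$, and by~\eqref{e.dil} all the sets $\Phi_t\mathcal A$ lie in a ball of mass at most $2$. This gives $\gamma(\mathcal A)\leq C\delta^{(1-5c_0)m}$. Since $5c_0+2nc_0<\frac12$, summing over the outcomes proves~\eqref{e.irreg}.

\medskip
\textit{Step 2.} For $t\in[0,1]$, let $\Upsilon(P,t):=\log\|P\|_{t\eta}$. This function is locally Lipschitz on $P\neq0$. We construct a smooth vector field $v(P,t)$ such that
\begin{equation}\label{e.HJ}
|(\partial_t+\partial_v)\Upsilon|\leq\delta^{m/2}
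\end{equation}
at every point of differentiability at which $P$ is regular and $\frac12\leq\|P\|_0\leq2$.

Denote by $\eta(z,w)$ the holomorphic polynomial such that $\eta(z,\bar z)=\eta(z)$. A maximum point $z$ of $|P|_{t\eta}$ satisfies $|P|_0(z)\geq(1-\delta)\|P\|_0$. It is thus interior to $U$, and
\begin{equation*}
\bar z=\frac{\partial P}P(z)-t\,\partial_z\eta(z,\bar z).
\end{equation*}
We solve this equation by iteration. On the set where $P\neq0$, define the holomorphic functions
\begin{equation*}
w_0:=\frac{\partial P}P,\qquad w_{i+1}:=w_0-t\,\partial_z\eta(z,w_i),\qquad F_{P,t}:=\tfrac12P\,\eta(z,w_m).
\end{equation*}
Near $\bar z$, the iteration contracts by a factor $D^C|\eta|\leq\delta^2$. Therefore
\begin{equation}\label{e.F}
\big|F_{P,t}(z)/P(z)-\tfrac12\eta(z)\big|\leq\delta^m\quad\text{at every maximum point $z$ of }|P|_{t\eta}.
\end{equation}

It remains to replace $F_{P,t}$ by a polynomial which depends smoothly on $P$. Let $(\varrho_\alpha)$ be a smooth tensor product partition of unity on $\PP$, of mesh $\delta^2$ in orthonormal coordinates for $q_0$. The supports have diameter at most $\delta/10$ for $\|\cdot\|_0$, and $\sum_\alpha\|\nabla^j\varrho_\alpha\|\leq\delta^{-3j}$ for $j\leq m$. Whenever the support of $\varrho_\alpha$ contains a regular polynomial of norm in $[\frac12,2]$, we choose one, denoted by $P_\alpha$. We let $S_\alpha$ be the corresponding finite set and $I_\alpha$ the operator of Lemma~\ref{l.interp} for $S_\alpha$ and the exponent $c_1$.

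For $P$ in the support of $\varrho_\alpha$, the maximum points of $|P|_{t\eta}$ lie in $Z(P_\alpha)$. Cauchy's formula on balls of radius $D^{-1/2}$ shows that $|P|_0$ is $C\sqrt D$-Lipschitz on $\frac12U$. Thus $|P|_0\geq\frac14$ and $|w_0|\leq D$ on the $1/D$-neighbourhood of $S_\alpha$. On this neighbourhood, $F_{P,t}$ and its derivatives of order at most $m$ in $(P,t)$ are bounded by $D^C|\eta|$ for $|\cdot|_0$. We define
\begin{equation*}
v(P,t):=\sum_\alpha\varrho_\alpha(P)\,I_\alpha F_{P,t},
\end{equation*}
where the sum is over the indices for which $P_\alpha$ exists. In the real model $F_{P,t}$ commutes with conjugation, so that $v$ takes values in $\PP$.

At a point of differentiability, the differential of $\Upsilon$ is that of $\log|P|_{t\eta}(z)$, for any maximum point $z$. Hence
\begin{equation*}
(\partial_t+\partial_v)\Upsilon=\Re\big(v(z)/P(z)\big)-\tfrac12\eta(z).
\end{equation*}
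If $P$ is regular with norm in $[\frac12,2]$, every index with $\varrho_\alpha(P)\neq0$ occurs in the sum. The estimate~\eqref{e.HJ} then follows from~\eqref{e.F} and Lemma~\ref{l.interp}. For the other polynomials with norm in $[\frac12,2]$, the left side of~\eqref{e.HJ} is at most $1$.

We record the dependence on $\eta$. The field $v$ is a linear form in $\eta$, whose coefficients are smooth in $P$ and polynomial in $t\eta$. The derivatives of order $j\leq m$ of these coefficients, in the variables $(P,t\eta)$, are bounded by $C\delta^{-1-3j}$.

\medskip
\textit{Step 3.} For a smooth function $\Theta(P,t)$, define
\begin{equation*}
\mathcal I_t[\Theta]:=\int_{\{\|P\|_{t\eta}\leq1\}}\Theta(P,t)\,d\gamma,\qquad\mathcal D\Theta:=\partial_t\Theta+\divg(\Theta v)-\tau\,\Theta\,\partial_vq_0.
\end{equation*}
We claim that, with the supremum taken over $\|P\|_0\leq2$ and over $[0,1]$,
\begin{equation}\label{e.ward}
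\Big|\mathcal I_t[\Theta]-\mathcal I_0[\Theta]-\int_0^t\mathcal I_{t'}[\mathcal D\Theta]\,dt'\Big|\leq\kappa^{-M}\sup|\Theta|.
\end{equation}
Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\delta,\infty)$. An integration by parts gives, for almost every $t$,
\begin{equation*}
\frac d{dt}\int\varphi(\Upsilon)\Theta\,d\gamma=\int\varphi(\Upsilon)\,\mathcal D\Theta\,d\gamma+\int\varphi'(\Upsilon)\,\Theta\,(\partial_t+\partial_v)\Upsilon\,d\gamma.
\end{equation*}
We use polar coordinates, with radial variable $\log\|P\|_0$. Along each ray, $\Upsilon$ differs from this variable by a constant of size at most $\delta^2$, and the density of $\gamma$ varies by a factor at most $2$ on the interval $[-2\delta,2\delta]$. Hence, for every cone $\mathcal C'$,
\begin{equation*}
\int_{\mathcal C'}|\varphi'(\Upsilon)|\,d\gamma\leq C\delta^{-1}\gamma(\mathcal C'\cap\Sigma).
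\end{equation*}
We apply this to $\mathcal C$ and to its complement. By~\eqref{e.irreg} and~\eqref{e.HJ}, the integral containing $\varphi'$ is at most $C\delta^{m/2-1}\sup|\Theta|$. We integrate in $t$ and let $\varphi$ decrease to the indicator function of $(-\infty,0]$. This proves~\eqref{e.ward}.

We now have $G(\eta,y+y',\tau)=\mathcal I_1[\Theta_1]/\mathcal I_1[\Theta_0]$, where
\begin{equation*}
\Theta_0:=e^{-\tau(q_{t\eta}-q_0)},\qquad\Theta_1:=|P|_{t\eta}(y+ty')^2\,\Theta_0.
\end{equation*}
These are smooth functions of $(P,t\eta,ty')$, whose derivatives of order $j\leq m$ are bounded by $C\delta^{-j}$ for $\|P\|_0\leq2$. By the end of Step 2, each application of $\mathcal D$ produces one factor which is linear in $(\eta,y')$ and costs at most $C\delta^{-5}$. Thus $\mathcal D^j\Theta_i$ is, at $t=0$, a homogeneous polynomial of degree $j$ in $(\eta,y')$, and
\begin{equation*}
|\mathcal D^j\Theta_i|\leq C(\kappa^{-1/3}\delta^{-5})^j\leq C\kappa^{-j/4}\qquad(j\leq4M).
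\end{equation*}
Iterating~\eqref{e.ward} gives
\begin{equation*}
\mathcal I_1[\Theta_i]=\sum_{j<4M}\frac1{j!}\,\mathcal I_0[\mathcal D^j\Theta_i]+O(\kappa^{-M}).
\end{equation*}
For $i=0$ the sum is $1+O(\kappa^{-1/4})$. We expand its inverse in a geometric series, truncated after $4M$ terms, and obtain the required polynomial. Its coefficients are continuous in $(y,\tau)$, since $v$ does not depend on these parameters.
\end{proof}

\section{Expansion of the volume and of the number of small sections}\label{s.proofs}

The polynomials of Proposition~\ref{p.taylor} depend on $\kappa$. We show that their coefficients converge by using the same polynomial for all $k\in[\kappa,4\kappa]$ and comparing the results for $\kappa$ and $2\kappa$.

\subsection{Expansion of the volume}

\begin{proof}[Proof of Theorem~\ref{t.vol}]
Fix a large integer $M$. Let $\kappa$ be a power of $2$, let $k\in[\kappa,4\kappa]$, and set $T:=\log^2\kappa$. For a normal chart, define
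\begin{equation*}
\eta_\ep:=\sum_{j=3}^J\ep^{j-2}\phi_j.
\end{equation*}
This polynomial differs from the weight of Proposition~\ref{p.model} by $O(\ep^{J-1}D^{(J+1)/2})$ in $C^2(U)$. By Lemma~\ref{l.stab}, we may choose $J$, depending only on $M$ and $n$, so that the replacement changes $G$ by $O(\kappa^{-M-1})$ whenever $D\leq\kappa^{1/10}$ and $\tau\leq T$. Let $a$ be given by Proposition~\ref{p.taylor} for $J$ and $M+1$. We use the complex model with degree $D:=\lceil\kappa^{a/2}\rceil$ and the real model with degree $2000D$, and we denote by $\mathcal F_\CC$ and $\mathcal F_\R$ the corresponding functions
\begin{equation*}
\mathcal F(\eta,y):=\int_0^TG(\eta,y,\tau)\,d\tau+T\log\Big(\frac\pi T\Big)G(\eta,y,T).
\end{equation*}
By Lemma~\ref{l.formula} and Proposition~\ref{p.model}, we have
\begin{equation}\label{e.bF}
b_k(y)=\mathcal F(\eta_\ep,y)+O(\kappa^{-M})
\end{equation}
whenever that proposition applies. Both models are invariant under $z\mapsto-z$, and $\eta_{-\ep}(z)=\eta_\ep(-z)$. Hence
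\begin{equation}\label{e.parity}
\mathcal F(\eta_{-\ep},-y)=\mathcal F(\eta_\ep,y).
\end{equation}
We treat the points away from $X(\R)$ in Step 1 and the remaining ones in Step 2.

\medskip
\textit{Step 1.} Assume that $\dist(x,\bar x)\geq10\sqrt D$. We substitute $\eta_\ep$ in the polynomial which approximates $\mathcal F_\CC(\cdot,0)$. By~\eqref{e.parity}, we may keep only the even powers of $\ep$. This gives
\begin{equation*}
b_k(x)=\sum_j\mathbf a_j^\kappa(\phi)\,k^{-j}+O(\kappa^{-M}).
\end{equation*}
The number of terms is bounded independently of $\kappa$. Each $\mathbf a_j^\kappa$ is a polynomial in the coefficients of $\phi_3,\ldots,\phi_J$, homogeneous of weight $2j$ when $\phi_i$ is given the weight $i-2$. It does not depend on the manifold.

Every jet $(\phi_3,\ldots,\phi_J)$ in a neighbourhood of that of $\log(1+|z|^2)$ occurs at a point of $\mathbb P^n\sqcup\overline{\mathbb P^n}$, for a perturbation of the Fubini--Study metric. Choose finitely many of these jets, such that the values at them determine the polynomials of the degrees at hand. We apply Lemma~\ref{l.dyadic} to the sequence $b_k(x)$ for each of them. Its conclusion then holds for the coefficients of the polynomials $\mathbf a_j^\kappa$. These polynomials therefore have limits $\mathbf a_j$ for $j<M$, and on any $X$ we have
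\begin{equation}\label{e.bulk}
b_k(x)=\sum_{j<M}\mathbf a_j(\phi)\,k^{-j}+O(k^{1-M})\quad\text{uniformly on }\{\dist(x,\bar x)\geq10\sqrt D\}.
\end{equation}

We apply this to $X\sqcup\overline X$ and use the uniqueness of asymptotic expansions. It shows that $\mathbf a_j(\phi)$ depends neither on $M$ nor on the normal chart at $x$, and so defines a smooth function on $X$. Choose Bochner coordinates to order $J$. In these coordinates $\phi_3=0$, the form $\phi_4$ is linear in the curvature, and all the $\phi_i$ are universal polynomials in the curvature and its covariant derivatives. Thus $\mathbf a_j$ has the announced form and $\mathbf a_0$ is constant. The function $\mathbf a_1$ is linear in the curvature and unitarily invariant, hence a multiple of the scalar curvature. If $X(\R)$ is empty, integrating~\eqref{e.bulk} proves the theorem.

\medskip
\textit{Step 2.} In general, let $\mathcal R_k:=\int_X\big(b_k-\sum_{j<M}\mathbf a_jk^{-j}\big)$. The involution is an isometry, so that $\dist(x,\bar x)=2\dist(x,X(\R))$ in a fixed neighbourhood of $X(\R)$. By~\eqref{e.bulk}, the complement of the tube $\{\dist(\cdot,X(\R))\leq10\sqrt D\}$ contributes $O(k^{n+1-M})$ to $\mathcal R_k$.

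In a normal chart at $x\in X(\R)$, the normal space of $X(\R)$ is $i\R^n$. We parametrize the tube by the points $\exp_x(i\ep\xi)$, where $\xi\in\R^n$, $|\xi|\leq10\sqrt D$ and the exponential map is that of $g$. Then $d\mu=\ep^{-n}\mathcal J(x,\ep\xi)\,d\xi\,dx$, where $dx$ is the Riemannian measure of $X(\R)$, the function $\mathcal J$ is smooth on the normal bundle and $\mathcal J(x,0)=\pi^{-n}$. Let $y(\ep,\xi)$ be $\ep^{-1}$ times the coordinate of $\exp_x(i\ep\xi)$. It is smooth in $\ep$ and satisfies
\begin{equation*}
y(\ep,\xi)=i\xi+O(\ep D),\qquad y(-\ep,-\xi)=-y(\ep,\xi).
\end{equation*}
In particular $|y(\ep,\xi)|\leq\sqrt{2000D}/4$. By~\eqref{e.bF}, we have $k^{-n/2}\mathcal R_k=\Psi_\kappa(\ep)+O(k^{n+1-M})$, where
\begin{equation*}
\Psi_\kappa(\ep):=\int_{X(\R)}\int_{|\xi|\leq10\sqrt D}\Big(\mathcal F_\R\big(\eta_\ep,y(\ep,\xi)\big)-\sum_{j<M}\ep^{2j}\mathbf a_j\big(\exp_x(i\ep\xi)\big)\Big)\mathcal J(x,\ep\xi)\,d\xi\,dx.
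\end{equation*}
This function is defined for $|\ep|\leq\kappa^{-1/2}$, and it is even by~\eqref{e.parity}.

We approximate $\mathcal F_\R$ by Proposition~\ref{p.taylor}, with base point $i\xi$. The resulting polynomial has bounded degree and is at most $CT\log T$ on a ball of radius $\kappa^{-1/3}$, so that it is $\kappa$-Lipschitz there. We can thus replace $y$, $\mathbf a_j$ and $\mathcal J$ by their Taylor polynomials in $\ep$, of a large fixed degree. It follows that $\Psi_\kappa$ is within $C\kappa^{n-M}$ of a polynomial in $\ep$ of bounded degree, which can be taken even. Its constant term is the product of $\vol_g(X(\R))$ and of a number which does not depend on $X$.

Lemma~\ref{l.dyadic} now gives
\begin{equation*}
k^{-n/2}\mathcal R_k=\sum_{j<M-n-1}r_jk^{-j}+O(k^{n+2-M}),
\end{equation*}
with $r_0=\rho_n\vol_g(X(\R))$. Increasing $M$ changes the left side by $O(k^{n/2-M})$, so the numbers $r_j$ do not depend on $M$. Since $M$ is arbitrary, Lemma~\ref{l.formula} yields~\eqref{e.main}.
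\end{proof}

\subsection{Expansion of the number of small sections}

\begin{proof}[Proof of Theorem~\ref{t.arith}]
Take $X=\XX(\CC)$ with its natural real structure. Then $\Gamma_k:=H^0(\XX,\mathcal L^k)$ is a lattice in $\HH$. Since $\Lb$ is ample, $\Gamma_k$ has for large $k$ a basis of sections of supremum norm at most $e^{-ck}$; see~\cite[Section 2.1]{Ch}. The associated parallelepiped lies in $Ne^{-ck}\B$. The union of its translates by the points of $\Gamma_k\cap\B$ therefore lies between the two sets $(1\pm Ne^{-ck})\B$, and
\begin{equation}\label{e.count}
\hat h^0(k\Lb)=\log\vol\B-\log\covol\Gamma_k+O(N^2e^{-ck}).
\end{equation}

Let $\covol'$ be the covolume for the $L^2$ product of the fixed measure $\omega^n/n!$. For large $k$ the higher cohomology of $\mathcal L^k$ vanishes. The arithmetic Riemann--Roch theorem~\cite[Theorem 7]{GS92} then states that
\begin{equation*}
-\log\covol'\Gamma_k=\mathsf P(k)-\log\mathsf T_k,
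\end{equation*}
where $\mathsf T_k$ is the analytic torsion of $L^k$ and $\mathsf P$ is a polynomial of degree at most $n+1$, whose coefficient of degree $n+1$ is $\Lb^{\,n+1}/(n+1)!$. By~\cite[Theorem 1.1]{Fi} and~\cite{BV},
\begin{equation*}
-2\log\mathsf T_k\simeq\sum_{j\geq0}(\alpha'_j\log k+\beta'_j)\,k^{n-j},\qquad\alpha'_0=\frac n2\int_X\frac{\omega^n}{n!}.
\end{equation*}
Finally $\log\covol\Gamma_k=\log\covol'\Gamma_k+\frac n2N\log k$, and for large $k$ the dimension $N$ is a polynomial with leading term $k^n\int_X\omega^n/n!$. We insert these identities and~\eqref{e.main} in~\eqref{e.count}. This gives the expansion, with $\alpha_0=(\frac n4-\frac n2)\int_X\omega^n/n!$.
\end{proof}

\appendix
\section{Technical estimates}\label{s.app}

The first lemma provides the interpolation operators of Section~\ref{s.taylor}. No separation is assumed between the points.

\begin{lemma}\label{l.interp}
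Let $m\in\N$ and $b\in(0,1)$. There exist $a_0>0$ and $D_0$ such that the following holds if $D_0\leq D\leq\delta^{-a_0}$. Let $S\subseteq\{|z|\leq\sqrt D+2\}$ have at most $2m$ points. There is a linear map $I$, from the bounded holomorphic functions on the $1/D$-neighbourhood of $S$ to the polynomials of degree at most $D$, such that whenever $\sup|F|_0\leq1$,
\begin{equation*}
\|IF\|_0\leq\delta^{-b},\qquad|IF-F|_0\leq\delta^m\ \text{ on the $\delta^b$-neighbourhood of }S.
\end{equation*}
If $S$ is invariant under conjugation, $I$ can be chosen to commute with the map $F\mapsto F^*$, where $F^*(z):=\overline{F(\bar z)}$.
\end{lemma}

\begin{proof}
Let $K:=4m(m+3)/b$ and $\rho_i:=\delta^{b/K^i}$. The $\delta^b$-neighbourhood of $S$ is covered by the balls of radius $2\rho_0$ centred on $S$. Suppose that it is covered by balls of radius $2\rho_i$, two of whose centres are at distance less than $\rho_{i+1}$. We can then delete one of these centres and increase the radius to $2\rho_{i+1}$. After fewer than $2m$ steps, we obtain a number $\rho=\rho_{i+1}$ and points $z_j\in S$ at mutual distances at least $\rho$, such that the balls of radius $2\rho^K$ centred at these points cover the neighbourhood.

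Let $\nu$ be the least integer such that $\rho^{K\nu}\leq\delta^{m+2}$. It is bounded in terms of $m$ and $b$. Since $\rho^K\geq\delta$, we have $\rho^{K\nu}\geq\delta^{m+3}$, and thus $\rho^{-2m\nu}\leq\delta^{-b/2}$.

Let $d_j:=\min(\lfloor|z_j|^2\rfloor,D-2m\nu)$, so that $0\leq|z_j|-\sqrt{d_j}\leq3$. Let $p_j$ be the multiple of $(z\cdot\bar z_j)^{d_j}$ for which $|p_j|_0(z_j)=1$; it is a constant if $d_j=0$. The function $d_j\log r-r^2/2$ is maximal at $r=\sqrt{d_j}$, and its second derivative is at least $-2$ beyond this point. Hence $\|p_j\|_0\leq e^9$. Define
\begin{equation*}
Q_j:=p_j\prod_{l\neq j}\Big(\frac{(z-z_l)\cdot\overline{(z_j-z_l)}}{|z_j-z_l|^2}\Big)^\nu,\qquad IF:=\sum_jQ_j\,\mathcal T_j(F/Q_j),
\end{equation*}
where $\mathcal T_j$ denotes the Taylor polynomial of degree $\nu-1$ at $z_j$. The polynomial $IF$ has degree at most $D$, and $IF-F$ vanishes to order $\nu$ at each $z_j$.

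On the ball of centre $z_j$ and radius $\rho/D^2$, the quotient $Q_j/Q_j(z_j)$ is a product of at most $D$ factors, each within $D^{-2}$ of $1$. So $|F/Q_j|\leq C$ there. Cauchy's formula gives
\begin{equation*}
\|IF\|_0\leq D^C\rho^{-2m\nu}\leq\delta^{-b},
\end{equation*}
if $a_0$ is small. The weight $e^{-|z|^2/2}$ varies by a bounded factor on the ball of centre $z_j$ and radius $1/D$. By the Schwarz lemma on this ball, we have $|IF-F|_0\leq C\delta^{-b}(2D\rho^K)^\nu\leq\delta^m$ for $|z-z_j|\leq2\rho^K$. For the last assertion, replace $IF$ by $\frac12(IF+(IF^*)^*)$.
\end{proof}

The second lemma turns approximations on overlapping intervals into an asymptotic expansion.

\begin{lemma}\label{l.dyadic}
Let $(u_k)$ be a real sequence and $M\geq1$ an integer. Assume that, for each large power $\kappa$ of $2$, there is a polynomial $\sum_jp_j^\kappa t^j$, of degree bounded independently of $\kappa$, such that $|u_k-\sum_jp_j^\kappa k^{-j}|\leq C\kappa^{-M}$ for all integers $k\in[\kappa,4\kappa]$. Then $p_j^\kappa$ has a limit $p_j$ for each $j<M$, and
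\begin{equation*}
\sum_jp_j^\kappa k^{-j}=\sum_{j<M}p_jk^{-j}+O(k^{-M}\log k)\qquad(\kappa\leq k\leq4\kappa).
\end{equation*}
\end{lemma}

\begin{proof}
The polynomial $\sum_j(p_j^{2\kappa}-p_j^\kappa)\kappa^{-j}t^j$ is $O(\kappa^{-M})$ at the points $t=\kappa/k$, for $2\kappa\leq k\leq4\kappa$. Lagrange interpolation at well separated points of this set gives $|p_j^{2\kappa}-p_j^\kappa|\leq C\kappa^{j-M}$. Summing over the powers of $2$, we find $p_j^\kappa=p_j+O(\kappa^{j-M})$ for $j<M$, and $p_j^\kappa=O(\kappa^{j-M}\log\kappa)$ for $j\geq M$.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AB} A. Abbes and T. Bouche. Th\'eor\`eme de Hilbert--Samuel ``arithm\'etique''. \emph{Ann. Inst. Fourier}, 45, 1995.

\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov. Random normal matrices and Ward identities. \emph{Ann. Probab.}, 43, 2015.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

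\bibitem{BB} R. Berman and S. Boucksom. Growth of balls of holomorphic sections and energy at equilibrium. \emph{Invent. Math.}, 181, 2010.

\bibitem{BV} J.-M. Bismut and \'E. Vasserot. The asymptotics of the Ray--Singer analytic torsion associated with high powers of a positive line bundle. \emph{Comm. Math. Phys.}, 125, 1989.

\bibitem{Ch} F. Charles. Arithmetic ampleness and an arithmetic Bertini theorem. arXiv:1703.02481.

\bibitem{Da} P. Dario. Quantitative homogenization of the disordered $\nabla\phi$ model. \emph{Electron. J. Probab.}, 24, 2019.

\bibitem{DMN} T.-C. Dinh, X. Ma and V.-A. Nguy\^en. Equidistribution speed for Fekete points associated with an ample line bundle. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 50, 2017.

\bibitem{Fi} S. Finski. On the full asymptotics of analytic torsion. \emph{J. Funct. Anal.}, 275, 2018. arXiv:1705.02779.

\bibitem{GS91} H. Gillet and C. Soul\'e. On the number of lattice points in convex symmetric bodies and their duals. \emph{Israel J. Math.}, 74, 1991.

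\bibitem{GS92} H. Gillet and C. Soul\'e. An arithmetic Riemann--Roch theorem. \emph{Invent. Math.}, 110, 1992.

\bibitem{HS} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.}, 74, 1994.

\bibitem{Ka} B. S. Kashin. Some properties of the space of trigonometric polynomials with a uniform norm. \emph{Trudy Mat. Inst. Steklov.}, 145, 1980.

\bibitem{Ko1} K. K\"ohler. The full asymptotic expansion of analytic torsion on homogeneous spaces. arXiv:2602.08132.

\bibitem{Ko2} K. K\"ohler. Asymptotics of holomorphic torsion on orbifolds and an equivariant arithmetic Hilbert--Samuel theorem. arXiv:2609.02192.

\bibitem{MMbook} X. Ma and G. Marinescu. \emph{Holomorphic Morse inequalities and Bergman kernels}. Birkh\"auser, 2007.

\bibitem{MM} X. Ma and G. Marinescu. Exponential estimate for the asymptotics of Bergman kernels. \emph{Math. Ann.}, 362, 2015. arXiv:1310.3776.

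\bibitem{Mc} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128, 1997.

\bibitem{MP} P. Mi{\l}o\'s and R. Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.}, 340, 2015.

\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.}, 183, 1997.

\bibitem{Ri} T. Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.}, 274, 2007.

\bibitem{Wi} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.}, 5, 1971.

\bibitem{Wu} H. Wu. Growth rate of balls of holomorphic sections on compact Riemann surfaces. arXiv:2604.12333.

\bibitem{Ze} S. Zelditch. Szeg\H{o} kernels and a theorem of Tian. \emph{Int. Math. Res. Not.}, 1998.

\bibitem{Zh} S. Zhang. Positive line bundles on arithmetic varieties. \emph{J. Amer. Math. Soc.}, 8, 1995.

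\end{thebibliography}

\end{document}
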